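# Stable states of Onsager's hard-rod model are uniaxial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every local minimizer of Onsager's 1949 free energy, with the exact excluded-volume kernel |x × y|, is either isotropic or a prolate uniaxial nematic. This answers a question of Ball. The result holds at every concentration, in every dimension, and for a general class of kernels with infinitely many modes. The key step is that a stable state is determined by its second moments.

For the Onsager kernel we also prove that, outside a finite set of concentrations, the global minimizer is unique up to rotation and every local minimizer has a spectral gap. In the plane we obtain uniqueness and a gap throughout the ordered regime.

## 1. Introduction

Let $d\ge2$. Integrals are over $\mathbb S^{d-1}$ with respect to the uniform probability measure. For a kernel $W$, write $Wf(x)=\int W(x,y)f(y)\,dy$. For $\kappa>0$ and a probability density $\rho$, set
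$$
F_\kappa(\rho)=\int\rho\log\rho-\frac\kappa2\langle\rho,W\rho\rangle .
$$
Onsager's model of hard rods [14] has
$$
W=-S,\qquad S(x,y)=\sqrt{1-(x\cdot y)^2},
$$
with $\kappa$ proportional to the concentration.

A *critical point* is a positive continuous density such that $\log\rho-\kappa W\rho$ is constant. For a positive continuous weight $\omega$, define on the mean-zero space $L^2_0$ the form
$$
H_\omega(f)=\int\frac{f^2}{\omega}-\kappa\langle f,Wf\rangle .
$$
A *stable state* is a critical point $\rho$ with $H_\rho\ge0$. Every local minimizer is a stable state (§2).

Let $T_\rho\subset\ker H_\rho$ be the tangent space to the rotation orbit of $\rho$. We call $\rho$ *nondegenerate* if $\ker H_\rho=T_\rho$.

For a stable state, nondegeneracy means a spectral gap modulo rotations for the flow $\partial_t\rho=\Delta\rho-\kappa\nabla\cdot(\rho\nabla W\rho)$. Indeed, as in [11], the linearized operator is self-adjoint with compact resolvent on a weighted $H^{-1}$ space, and its Dirichlet form is $H_\rho$.

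### Previous results

**Finitely many modes.** For the Maier–Saupe kernel $(x\cdot y)^2$ in $d=3$, all critical points are axisymmetric (Fatkullin–Slastikov [5], Liu–Zhang–Zhang [9]). Stable states with an added dipolar term are treated in [18], and higher dimensions in [6]. For two modes on the circle, Lucia–Vukadinovic [10] obtained exact multiplicities. Mun–Rosenzweig [11] proved a spectral gap for the ordered phase of $\cos\theta+m\cos2\theta$ when $m\le1.59\times10^{-4}$. All these proofs use a finite-dimensional reduction, which the Onsager kernel does not have.

**The Onsager kernel, $d\ge3$.** Kayser–Raveché [8] computed axisymmetric branches. Vollmer [16] proved that the first bifurcation from $\rho=1$ is transcritical and locally uniaxial. Shalova–Schlichting [15] showed that the transition is discontinuous.

Ball [1] proved that non-axisymmetric critical points exist, and many more appear numerically [17]. He left open "whether for general kernels, and in particular for the Onsager kernel, local or global minimizers … are axisymmetric". I know of no answer since.

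**The Onsager kernel, $d=2$.** Critical points have a reflection symmetry [3], and the local bifurcations are known [13]. Mun–Rosenzweig [12] proved that the transition is continuous and occurs at $\kappa=3\pi/2$. They identify the non-perturbative spectral gap for multimodal interactions as a difficult open problem.

### New results

Assume
$$
W(x,y)=\sum_{n\ge0}a_n(x\cdot y)^{2n},\qquad a_1>0,\quad a_1\ge a_2\ge\dots\ge0,\quad \sum_{n\ge1} a_n<\infty. \tag{A}
$$
The Onsager kernel satisfies (A), with $a_1=\frac12$ and $a_{n+1}/a_n=\frac{2n-1}{2n+2}$. So does $-S^p$ for every $0<p\le2$.

Write $M(f)=\int f\,x\otimes x$.

**Theorem 1.** *Assume (A), and let $d\ge2$ and $\kappa>0$.*

*(a) Two stable states with the same matrix $M$ are equal.*

*(b) Every nonconstant stable state has the form $\rho(x)=\phi((x\cdot e)^2)$, where $e$ is a unit vector and $\phi$ is strictly increasing.*

*(c) For such a state, $\ker H_\rho=T_\rho\oplus N_\rho$, where $\dim T_\rho=d-1$, $\dim N_\rho\le1$, and $N_\rho$ consists of functions of $(x\cdot e)^2$.*

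We call the states in (b) *nematic*, with axis $e$. Some hypothesis on $W$ is necessary, even for global minimizers (§8).

**Theorem 2.** *Let $W$ be the Onsager kernel and $d\ge3$.*

*(a) For each $\kappa$ there are finitely many stable states up to rotation. The ratio of two distinct ones with the same axis $e$ is strictly monotone in $(x\cdot e)^2$.*

*(b) For all but finitely many $\kappa$, the global minimizer is unique up to rotation and every stable state is nondegenerate.*

*(c) For all large $\kappa$, the global minimizer is the only stable state up to rotation.*

**Theorem 3.** *Let $W$ be the Onsager kernel and $d=2$. For every $\kappa$ there is exactly one stable state up to rotation. It is constant for $\kappa\le3\pi/2$. It is nematic and nondegenerate for every $\kappa>3\pi/2$.*

I do not identify the exceptional set in Theorem 2(b), and the spectral gaps are not explicit.

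## 2. Preliminaries

Put $M_n(f)=\int f\,x^{\otimes2n}$, so that $M_1=M$. Then
$$
\langle f,Wf\rangle=\sum_{n\ge1}a_n|M_n(f)|^2\ge0\qquad(f\in L^2_0). \tag{1}
$$
The operator $W$ is compact and commutes with $O(d)$. In particular $W1$ is constant, and $W$ commutes with the rotation fields
$$
R_{ij}=x_j\partial_i-x_i\partial_j .
$$

**Regularity.** We have
$$
\int|\nabla_x(x\cdot y)^{2n}|\,dy\le C_d\int_0^\pi|\partial_t\cos^{2n}t|\,dt=2C_d .
$$
Hence $W$ maps $L^\infty$ to $C^1$. Commuting with the $R_{ij}$, it maps $C^k$ to $C^{k+1}$. So critical points are smooth. For smooth $\omega$, so are the elements of
$$
\ker H_\omega=\{f\in L_0^2:\ f/\omega-\kappa Wf\text{ is constant}\}.
$$

**Minimizers.** Global minimizers exist by the direct method. Suppose $\rho$ has finite entropy and minimizes $F_\kappa$ under perturbations that are small in $L^\infty$. Let $\nu$ be the density proportional to $e^{\kappa W\rho}$. By (1),
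$$
F_\kappa(\tilde\rho)-F_\kappa(\rho)\le\int\tilde\rho\log\frac{\tilde\rho}{\nu}-\int\rho\log\frac\rho\nu .
$$
If $\rho\ne\nu$, moving a little mass from $\{\rho>(1+\epsilon)\nu\}$ to $\{\rho<(1-\epsilon)\nu\}$ makes the right side negative. So $\rho=\nu$ is critical. Its second variation is $H_\rho$, so it is stable.

**A dual form of stability.** If $\rho$ is stable, then
$$
\operatorname{Var}_\rho(\kappa Wg)\le\kappa\langle g,Wg\rangle\qquad(g\in L^2_0). \tag{2}
$$
To see this, let $h=\kappa Wg$, $f=\rho\,(h-\int\rho h)$ and $v=\operatorname{Var}_\rho h=\int f^2/\rho$. By (1), Cauchy–Schwarz and stability,
$$
v^2=\kappa^2\langle f,Wg\rangle^2\le\kappa\langle f,Wf\rangle\cdot\kappa\langle g,Wg\rangle\le v\,\kappa\langle g,Wg\rangle .
$$

## 3. Stable states are determined by their second moments

The first lemma shows that stability passes to the logarithmic mean of two stable states.

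**Lemma 4.** *Let $\rho,\tilde\rho$ be stable states for the same $\kappa$, and let $\Lambda=\int_0^1\rho^t\tilde\rho^{1-t}\,dt$. Then $H_\Lambda\ge0$ and $\rho-\tilde\rho\in\ker H_\Lambda$.*

*Proof.* Put $f=\rho-\tilde\rho$. Then $f/\Lambda=\log\rho-\log\tilde\rho=\kappa Wf+\text{const}$, so $f\in\ker H_\Lambda$.

Suppose $H_\Lambda$ takes a negative value. By compactness, the quotient $\kappa\langle g,Wg\rangle/\int (g^2/\Lambda)$ attains a maximum $\lambda>1$ at some $g\in L^2_0$. With $h=g/\Lambda$,
$$
\kappa Wg=\lambda h+\text{const},\qquad \int\Lambda h=0 .
$$
By symmetry of $W$,
$$
\lambda\int fh=\kappa\langle f,Wg\rangle=\int g\,\frac f\Lambda=\int fh .
$$
So $\int fh=0$, which says that $h$ has the same mean $\bar h$ under $\rho$ and $\tilde\rho$.

Average (2) over the two states and use $\Lambda\le(\rho+\tilde\rho)/2$:
$$
\lambda\int\Lambda h^2=\kappa\langle g,Wg\rangle
\ge\lambda^2\int\frac{\rho+\tilde\rho}2(h-\bar h)^2
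\ge\lambda^2\int\Lambda(h-\bar h)^2
\ge\lambda^2\int\Lambda h^2 .
$$
This contradicts $\lambda>1$. ∎

The next proof sums a stability inequality over coordinate test functions, in the spirit of Hersch [7].

**Lemma 5.** *If $H_\omega\ge0$, then $M$ is injective on $\ker H_\omega$.*

*Proof.* Let $f\in\ker H_\omega$ with $M(f)=0$. Then every $x_ix_jf$ lies in $L^2_0$. We have
$$
\sum_{i,j}\int\frac{(x_ix_jf)^2}{\omega}=\int\frac{f^2}\omega=\kappa\langle f,Wf\rangle,
\qquad
\sum_{i,j}|M_n(x_ix_jf)|^2=|M_{n+1}(f)|^2 .
$$
Therefore
$$
0\le\sum_{i,j}H_\omega(x_ix_jf)=\kappa\sum_{n\ge2}(a_n-a_{n-1})\,|M_n(f)|^2 .
$$
By (A), every term on the right vanishes.

If $n\ge1$ and $a_n>0$, there is $k>n$ with $a_k<a_{k-1}$, because $a_k\to0$. Then $M_k(f)=0$, and contracting indices gives $M_n(f)=0$. Hence $\int f^2/\omega=\kappa\langle f,Wf\rangle=0$. ∎

Lemmas 4 and 5 prove Theorem 1(a). Comparing a stable state with its images under $O(d)$ gives the following.

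**Corollary 6.** *A stable state $\rho$ is invariant under every orthogonal map that commutes with $M(\rho)$.*

## 4. Uniaxiality

Let $\rho$ be stable. Choose coordinates in which $M(\rho)=\operatorname{diag}(\gamma_1,\dots,\gamma_d)$. By Corollary 6, $\rho$ is even in each coordinate.

Let $\Omega=\{x:x_l>0\text{ for all }l\}$. For $i\ne j$, let $E_{ij}\subset L_0^2$ consist of the functions that are odd in $x_i$ and in $x_j$, and even in the other coordinates. They are determined by their values on $\Omega$. Set
$$
\lambda_{ij}=\max_{0\ne g\in E_{ij}}\frac{\kappa\langle g,Wg\rangle}{\int g^2/\rho}\in(0,1].
$$

Expand $W$ in the variables $p_l=x_ly_l$. The series converges absolutely, since $\sum|p_l|\le1$. On $E_{ij}$, the operator $W$ acts through a kernel $W_{ij}$ on $\Omega\times\Omega$. This kernel is $2^d$ times the sum of the terms that are odd in $p_i$ and in $p_j$, and even in the other $p_l$. In particular $W_{ij}\ge a_1p_ip_j>0$.

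Replacing $g$ by $|g|$ on $\Omega$ shows that every maximizer has one sign on $\Omega$. By the eigenvalue equation $\lambda_{ij}g=\kappa\rho Wg$, a nonnegative maximizer is continuous and satisfies
$$
g\ge c\,x_ix_j\quad\text{on }\Omega,\qquad c>0. \tag{3}
$$

Differentiating the critical point equation gives $R_{ij}\rho\in E_{ij}\cap\ker H_\rho$. Integration by parts gives $\int x_ix_jR_{ij}\rho=\gamma_i-\gamma_j$. Consequently
$$
\gamma_i>\gamma_j\quad\Longrightarrow\quad\lambda_{ij}=1\ \text{ and }\ R_{ij}\rho>0\text{ on }\Omega. \tag{4}
$$

We now compare different spaces $E_{ij}$ by a two-point rearrangement (cf. [2]).

**Lemma 7.** *If $\gamma_i>\gamma_j$ and $k\notin\{i,j\}$, then $\lambda_{jk}<\lambda_{ik}$.*

*Proof.* Let $\tau$ exchange $x_i$ and $x_j$, and let $\Omega^+=\Omega\cap\{x_i>x_j\}$. By (4), $\rho(x)>\rho(\tau x)$ on $\Omega^+$.

Let $g\in E_{jk}$ be a maximizer that is positive on $\Omega$. Define $g^*\in E_{ik}$ by
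$$
g^*(x)=\max\{g(x),g(\tau x)\},\qquad g^*(\tau x)=\min\{g(x),g(\tau x)\}\qquad(x\in\Omega^+).
$$

*The denominator decreases.* As $x_j\to0$ we have $g(x)\to0$, while $g(\tau x)\ge c\,x_ix_k$ by (3). So $g(x)<g(\tau x)$ on a nonempty open subset of $\Omega^+$. Since $g^*$ puts the larger value where $\rho$ is larger,
$$
\int (g^*)^2/\rho<\int g^2/\rho .
$$

*The numerator does not decrease.* Expanding $W$ in powers of $p_i+p_j$ gives
$$
W_{ik}=\sum_{n\text{ odd}}C_n\big[(p_i+p_j)^n+(p_i-p_j)^n\big],
$$
where $C_n\ge0$ depends only on the $p_l$ with $l\ne i,j$. For $x,y\in\Omega^+$, put
$$
A=x_iy_i+x_jy_j,\quad A'=x_iy_j+x_jy_i,\quad B=x_iy_i-x_jy_j,\quad B'=x_iy_j-x_jy_i .
$$
Then $A\pm A'=(x_i\pm x_j)(y_i\pm y_j)\ge0$ and $B\pm B'=(x_i\mp x_j)(y_i\pm y_j)\ge0$.

For $h\in E_{ik}$ and $x\in\Omega^+$, write $h(x)=h_0(x)+h_1(x)$ and $h(\tau x)=h_0(x)-h_1(x)$. Then $\langle h,Wh\rangle$ is a fixed positive multiple of
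$$
\begin{aligned}
\iint_{\Omega^+\times\Omega^+}\sum_{n\text{ odd}}C_n\Big[&(A^n+A'^n)\,h_0(x)h_0(y)+(B^n+B'^n)\,h_1(x)h_0(y)\\
&+(B^n-B'^n)\,h_0(x)h_1(y)+(A^n-A'^n)\,h_1(x)h_1(y)\Big].
\end{aligned}
$$
All four coefficients are nonnegative. Take $h=g\circ\tau\in E_{ik}$. Then $h_0\ge0$, and replacing $h_1$ by $|h_1|$ turns $h$ into $g^*$. Hence
$$
\langle g^*,Wg^*\rangle\ge\langle h,Wh\rangle=\langle g,Wg\rangle>0 .
$$
The two inequalities give $\lambda_{ik}>\lambda_{jk}$. ∎

**Proof of Theorem 1(b).** If all $\gamma_i$ are equal, $\rho$ is constant by Corollary 6. Otherwise, relabel so that $\gamma_1>\gamma_2$.

For every $k\ge3$, Lemma 7 gives $\lambda_{2k}<\lambda_{1k}\le1$. By (4), this forces $\gamma_k=\gamma_2$. So $\rho$ is invariant under $O(1)\times O(d-1)$ by Corollary 6, and is a function of $x_1^2$. This function is strictly increasing because $R_{12}\rho>0$ on $\Omega$. ∎

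**Proof of Theorem 1(c).** Let $f\in\ker H_\rho$. For $2\le j<k$, the component of $f$ in $E_{jk}$ lies in the kernel. It vanishes because $\lambda_{jk}<1$. So $M(f)_{jk}=0$.

This holds in every orthonormal basis of $e_1^\perp$, so that block of $M(f)$ is scalar. By subtracting a combination of the $d-1$ independent modes $R_{1j}\rho$, we may also assume $M(f)_{1j}=0$ for $j\ge2$.

Now $M(f)$ is traceless and invariant under $O(1)\times O(d-1)$, so it lies in a fixed line. By Lemma 5, $f$ is invariant too, and such $f$ form a space of dimension at most one. ∎

## 5. Ordering and a uniqueness criterion

From now on $W=-S$. Call a function *axial* if it depends only on $\theta=\arccos|x_1|\in[0,\pi/2]$. Primes denote $\theta$-derivatives. The law of $\theta$ has density $\mu(\theta)=c_d\sin^{d-2}\theta$.

Let $V=-\Delta W$. Applying the Laplacian to the sine of the geodesic distance gives, on even functions,
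$$
Vf=(d-1)Wf+
\begin{cases}
(d-2)\int S(\cdot,y)^{-1}f(y)\,dy,& d\ge3,\\[2pt]
\frac2\pi f,& d=2.
\end{cases}\tag{5}
$$
This operator is bounded and symmetric on $L^2$, and it commutes with rotations. The kernel $S^{-1}$ has positive coefficients as a series in $(x\cdot y)^2$. So, as in §4, $V$ acts on $E_{12}$ through a strictly positive kernel on $\Omega\times\Omega$, plus a nonnegative multiple of the identity.

**Lemma 8.** *Let $\omega$ be smooth and axial with $H_\omega\ge0$, and let $0\neq f\in\ker H_\omega$ be axial. Then $f/\omega$ is strictly monotone in $\theta$. Moreover, $\int f\,\Gamma\ne0$ for every continuous, strictly monotone axial function $\Gamma$.*

*Proof.* For any bounded axial $f\in L^2_0$, put
$$
\Phi(\theta)=\int_0^\theta f\mu,\qquad g=(-\Delta)^{-1}f,\qquad p=R_{12}g\in E_{12}.
$$
Since $-\mu g'=\Phi$, we have $p=x_2\Phi/(\mu\sin\theta)$ on $\Omega$. From $Wf=Vg$ and $\Delta=\sum_{i<j}R_{ij}^2$ we obtain
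$$
R_{12}Wf=Vp,\qquad \langle f,Wf\rangle=(d-1)\langle p,Vp\rangle .
$$

Now take $f$ as in the statement. The function $\tilde f=|\Phi|'/\mu$ has mean zero and satisfies $|\tilde f|\le|f|$. It corresponds to $|p|$ on $\Omega$. If $\Phi$ changed sign, we would get $H_\omega(\tilde f)<H_\omega(f)=0$.

So $\Phi$ has one sign, and $R_{12}(f/\omega)=\kappa Vp$ has a strict sign on $\Omega$. This is the first claim. It follows that $f$ changes sign exactly once, at some $\theta_0$. Then $\int f\,\Gamma=\int f\,(\Gamma-\Gamma(\theta_0))\ne0$. ∎

Lemmas 4 and 8 show that $\log(\rho/\tilde\rho)$ is strictly monotone for any two distinct axial stable states. This is the ordering statement of Theorem 2(a).

For a nematic state with axis $e_1$, put $U=-\kappa W\rho$. Then $\rho\propto e^{-U}$, and $U'>0$ on $(0,\pi/2)$ by (4). For $a,b>0$, define
$$
\psi(a,b)=(a-1)\int_0^\infty\frac{b\,dr}{(r+a)(r+b)^2}.
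$$
This function satisfies
$$
\psi<1,\qquad \psi(a,a)=\tfrac12\Big(1-\frac1a\Big),\qquad \psi(a,b)\le-\frac1{8\epsilon}\ \text{ if }a,b\le\epsilon\le\tfrac12 . \tag{6}
$$
For the last bound, restrict the integral to $r\le b$.

**Proposition 9.** *Let $\rho,\tilde\rho$ be nematic stable states, possibly equal, with axis $e_1$ and the same $\kappa$. Suppose that for some constant $\beta$,*
$$
U''>\beta\,\psi(\rho,\tilde\rho)\quad\text{and}\quad\tilde U''>\beta\,\psi(\tilde\rho,\rho)\qquad\text{on }(0,\pi/2).
$$
*Then $\rho=\tilde\rho$, and this state is nondegenerate.*

*Proof.* Define the smooth symmetric function
$$
G(a,b)=(a-1)(b-1)\int_0^\infty\frac{dr}{(r+1)(r+a)(r+b)} .
$$
It satisfies
$$
(a-b)G=(a-1)\log b-(b-1)\log a,\qquad G(a,a)=\log a+\frac1a-1,\qquad b\,\partial_bG=\psi .
$$
Let $\Gamma=U'\tilde U'+\beta\,G(\rho,\tilde\rho)$. Then
$$
\Gamma'=\tilde U'\,\big[U''-\beta\psi(\rho,\tilde\rho)\big]+U'\,\big[\tilde U''-\beta\psi(\tilde\rho,\rho)\big]>0 .
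$$

Put $u=\log\rho$ and $\tilde u=\log\tilde\rho$. The two quantities
$$
\int\rho\,\nabla u\cdot\nabla\tilde u=\kappa\langle\rho,V\tilde\rho\rangle,
\qquad
\int(\rho-1)\tilde u=\kappa\langle\rho-1,W(\tilde\rho-1)\rangle
$$
are symmetric in $\rho$ and $\tilde\rho$. Hence $\rho-\tilde\rho$ is orthogonal to both $U'\tilde U'$ and $G(\rho,\tilde\rho)$, and so to $\Gamma$. By Lemmas 4 and 8, $\rho=\tilde\rho$.

Next let $f=\rho v\in N_\rho$, so that $v=\kappa Wf+\text{const}$. Symmetry of $V$ gives $\int\nabla f\cdot\nabla u=\int\nabla v\cdot\nabla\rho$, which simplifies to
$$
\int f\,|\nabla u|^2=0 .
$$
Symmetry of $W$ gives $\int fu=\int v(\rho-1)=-\int f/\rho$, that is,
$$
\int f\,G(\rho,\rho)=0 .
$$
So $\int f\,\Gamma=0$, and $f=0$ by Lemma 8. ∎

## 6. Two applications of the criterion

**Proposition 10.** *If $d=2$, every nematic stable state is nondegenerate.*

*Proof.* By (5), $U''+U=\bar U\rho$, where $\bar U=2\kappa/\pi=\int U$. Jensen's inequality gives
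$$
\log\rho=-U-\log\int e^{-U}<\bar U-U .
$$
Hence
$$
U''>\bar U(\rho-1)+\log\rho\ge(\bar U+1)(1-1/\rho).
$$
Apply Proposition 9 with $\tilde\rho=\rho$ and $\beta=2(\bar U+1)$. ∎

**Proposition 11.** *If $d\ge3$ and $\kappa$ is large, there is at most one nematic stable state with axis $e_1$, and it is nondegenerate.*

*Proof.* Let $\rho$ be such a state, and let $\theta_*=\kappa^{-2/3}$. The constants $c,C>0$ below depend only on $d$.

*Step 1: first bounds.* We have $0\le U\le\kappa$ and $|\nabla U|\le\kappa$. So $\rho\ge e^{-1}\max\rho$ on a ball of radius $1/\kappa$, which gives $\rho\le C\kappa^{d-1}$.

Let $v_{ij}=\operatorname{Var}_\rho(x_ix_j)$. Testing stability with $\rho\,(x_ix_j-M(\rho)_{ij})$ and keeping only the term $n=1$ in (1) gives $v_{ij}\ge\frac\kappa2v_{ij}^2$. Therefore
$$
\iint S^2\rho\rho=1-|M(\rho)|^2=\sum_{i,j}v_{ij}\le\frac{2d^2}{\kappa}.
$$
It follows that $U(0)=\min U\le\int\rho U\le C\sqrt\kappa$. Hence $U\le C\sqrt\kappa$ on $[0,\theta_*]$.

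*Step 2: the tail.* By (5) and Jensen's inequality, on $[0,\theta_*]$ we have
$$
\Delta U\ge\frac{\kappa^2}U-(d-1)U\ge c\kappa^{3/2}.
$$
Integrating $(\mu U')'=\mu\Delta U$ gives $U'\ge c\kappa^{3/2}\theta$ there. So $U(\theta_*)-U(0)\ge c\kappa^{1/6}$. Since $\rho$ is decreasing,
$$
\rho\le C\kappa^{d-1}e^{-c\kappa^{1/6}}\le\kappa^{-2}\qquad\text{on }[\theta_*,\pi/2]. \tag{7}
$$

*Step 3: convexity in the core.* Let $x=(\cos\theta,\sin\theta,0,\dots,0)$ and $y_\perp=(y_3,\dots,y_d)$. For $y_\perp\ne0$, direct differentiation gives $(\partial_\theta^2+1)S=|y_\perp|^2/S^3$. By Tonelli's theorem,
$$
U''+U=\kappa\int\frac{|y_\perp|^2}{S(x,y)^3}\,\rho(y)\,dy \tag{8}
$$
in distributions, and hence almost everywhere. In particular $U''\ge-\kappa$.

By Step 1 and (7), for a small $\delta=\delta(d)$ the set $\{\delta/\kappa\le\theta(y)\le\theta_*\}$ has $\rho$-mass at least $\frac12$. The azimuthal mean of $|y_\perp|^2$ is $\frac{d-2}{d-1}\sin^2\theta(y)$, which is at least $c\kappa^{-2}$ on this set. If also $\theta(x)\le\theta_*$, then $S^3\le8\kappa^{-2}$ there. So (8) gives
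$$
U''\ge c\kappa-C\sqrt\kappa>1\qquad\text{on }[0,\theta_*].
$$

*Step 4: conclusion.* Take two such states. On $[0,\theta_*]$ we have $U''>1>\psi$. On $[\theta_*,\pi/2]$, (6) and (7) give $U''\ge-\kappa>-\kappa^2/8\ge\psi$. The same holds for $\tilde U$. Proposition 9 applies with $\beta=1$. ∎

## 7. Proofs of Theorems 2 and 3

Let $1/\kappa_\#$ be the top eigenvalue of $W$ on $L_0^2$. The constant state is stable exactly when $\kappa\le\kappa_\#$, and it is nondegenerate when $\kappa<\kappa_\#$. Since global minimizers exist, Proposition 11 proves **Theorem 2(c)**.

At $\kappa_\#$, the space $\ker H_1$ is a sum of spaces of spherical harmonics. By Lemma 5 it is the space of degree two. Its axial part is spanned by $P=x_1^2-1/d$. For $d=2$, the Fourier series of $|\sin\theta|$ gives $\kappa_\#=3\pi/2$.

Let $\Sigma$ be the set of pairs $(\kappa,\rho)$ where $\rho$ is a nematic stable state with axis $e_1$. We use the uniform topology on $\rho$.

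**Step 1: compactness.** Let $(\kappa_n,\rho_n)\in\Sigma$ with $\kappa_n\to\kappa\in[0,\infty)$. Since $|\nabla\log\rho_n|\le\kappa_n$, a subsequence converges to an axial, nonincreasing stable state $\rho$. Either $(\kappa,\rho)\in\Sigma$ or $\rho=1$.

*We claim that $\rho=1$ forces $d=2$ and $\kappa=\kappa_\#$.*

Put $\epsilon_n=\|\rho_n-1\|_\infty$ and $f_n=(\rho_n-1)/\epsilon_n$. Then $f_n=\Lambda_n(\kappa_nWf_n+c_n)$, where $\Lambda_n\to1$ is the logarithmic mean of $\rho_n$ and $1$. By compactness of $W$, a subsequence of $f_n$ converges uniformly to a nonzero, axial, nonincreasing element of $\ker H_1$. So $\kappa=\kappa_\#$, and the limit is $cP$ with $c>0$.

Let $\chi_n(t)=\log\int\rho_n^t$. Inequality (2) with $g=\rho_n-1$ reads
$$
\chi_n''(1)\le\chi_n'(1)-\chi_n'(0)=\int_0^1\chi_n''(t)\,dt .
$$
On the other hand, uniformly on $[0,1]$,
$$
\epsilon_n^{-3}\chi_n'''\to c^3\int P^3=\frac{8c^3(d-1)(d-2)}{d^3(d+2)(d+4)} .
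$$
For $d\ge3$ this makes $\chi_n''$ strictly increasing, a contradiction. The claim follows.

**Step 2: local structure.** Consider the analytic map $\Psi(\kappa,\rho)=\log\rho-\kappa W\rho$. It is defined on positive continuous axial densities, with values in continuous axial functions modulo constants.

At a point of $\Sigma$, the derivative $D_\rho\Psi$ is Fredholm of index zero. Its kernel is $N_\rho$, and its range is the annihilator of $N_\rho$. If $0\ne f\in N_\rho$, then $\int f\,\partial_\kappa\Psi=\kappa^{-1}\int fU\ne0$ by Lemma 8. So $D\Psi$ is always onto.

Near each point of $\Sigma$, the axial critical points therefore form an analytic arc. Along this arc, the Hessian has an axial zero mode exactly where $d\kappa=0$.

The eigenvalues of $\kappa\langle f,Wf\rangle$ relative to $\int f^2/\rho$ on $L^2_0$ depend continuously on $(\kappa,\rho)$. Rotation invariance keeps $d-1$ of them equal to $1$. By Theorem 1(c), the arc thus stays locally in $\Sigma$ in each of two cases:

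- The base point is nondegenerate. Then all the other eigenvalues stay below $1$.
- $\kappa$ is constant on the arc. Then $d$ eigenvalues stay equal to $1$, and the others stay below $1$.

**Step 3: finiteness for $d\ge3$.** Fix $\kappa$. Let $Z$ be the set of $\rho$ with $(\kappa,\rho)\in\Sigma$ whose arc has constant $\kappa$. This set is compact, by Step 1 and analyticity.

By Step 2, the arc through any point of $Z$ stays locally in $Z$. Its tangent $f\in N_\rho$ satisfies $\int fx_1^2\ne0$ by Lemma 8. So $\int\rho x_1^2$ has no maximum on $Z$, and $Z$ is empty.

Hence $\kappa$ is a nonconstant analytic function on every arc. By compactness, each fibre of $\Sigma$ is finite. This completes **Theorem 2(a)**. In the same way, $\Sigma$ has finitely many degenerate points over any bounded range of $\kappa$. By Proposition 11 it has finitely many in total.

**Step 4: branches.** For any $d\ge2$, let $\mathcal E$ consist of $\kappa_\#$ and the values of $\kappa$ at degenerate points of $\Sigma$. This set is finite. For $d=2$ it equals $\{\kappa_\#\}$, by Proposition 10.

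Let $I$ be a component of $(0,\infty)\setminus\mathcal E$. By Steps 1 and 2, the projection of $\Sigma$ to $\kappa$ is a proper local homeomorphism over $I$. So over $I$, the set $\Sigma$ is a finite union of disjoint analytic graphs.

**Proof of Theorem 2(b).** Add the constant state to these graphs. Let $\rho(\kappa)$ and $\tilde\rho(\kappa)$ be two distinct graphs over $I$. Since both consist of critical points,
$$
\frac d{d\kappa}\big[F_\kappa(\rho)-F_\kappa(\tilde\rho)\big]
=-\frac12\langle\rho-\tilde\rho,W(\rho+\tilde\rho)\rangle
=-\frac1{2\kappa}\int(\rho-\tilde\rho)\log(\rho\tilde\rho).
$$
This never vanishes. If $\tilde\rho=1$, that is clear. If both states are nematic, it follows from Lemmas 4 and 8.

So each pair of graphs has equal free energy at most once in $I$. There are finitely many intervals and finitely many pairs. Outside these crossing values and $\mathcal E$, the global minimizer is unique up to rotation and every stable state is nondegenerate. ∎

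**Proof of Theorem 3.** By Step 1, $\Sigma$ has no points with $\kappa$ small. By Step 4 it then has none over $(0,\kappa_\#)$. It has none over $\kappa_\#$ either, because a nondegenerate point would continue to smaller $\kappa$.

Over $(\kappa_\#,\infty)$ there is at least one graph, since the global minimizer is nematic. By Step 1, every graph tends to $\rho=1$ as $\kappa\downarrow\kappa_\#$.

At $(\kappa_\#,1)$, the kernel of $D_\rho\Psi$ is spanned by $P$, and the transversality condition $\langle P,WP\rangle\ne0$ holds. By the analytic Crandall–Rabinowitz theorem [4], the nonconstant axial critical points nearby form one analytic arc
$$
\big(\kappa(t),\,1+tP+O(t^2)\big).
$$
Points of $\Sigma$ have $t>0$. The function $\kappa(t)$ is nonconstant, so it is injective for small $t>0$. Hence there is exactly one graph. It is nondegenerate by Proposition 10. ∎

## 8. Two remarks

**Axisymmetry fails for general kernels.** Take $d=3$ and $W=t^4-2t^2$, where $t=x\cdot y$. For a probability measure $\nu$,
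$$
-\iint W\,d\nu\,d\nu=|M(\nu)|^2+\iint t^2(1-t^2)\,d\nu\,d\nu\ge\frac13 .
$$
Equality holds exactly when $\nu$ gives mass $\frac13$ to each of three orthogonal axes. As $\kappa\to\infty$, every weak limit of global minimizers attains equality. Such a measure is not axisymmetric, whereas weak limits of axisymmetric measures are. So for large $\kappa$, no global minimizer is axisymmetric. Ball's question therefore has a negative answer for general kernels and a positive one for Onsager's.

**Relation to the Kuramoto–Daido model.** Lemma 5 rests on the sign of the higher modes of $(1-(x\cdot y)^2)W$. For $W=\cos\theta+m\cos2\theta$, the analogous product is $(1-\cos\theta)W$. Its modes above the first are $(m-\frac12)\cos2\theta-\frac m2\cos3\theta$. Both coefficients are nonpositive exactly when $0\le m\le\frac12$. This is the range in which [11] finds a continuous transition driven by the first mode.
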